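\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{note}[thm]{Note}
\newtheorem{rk}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\gr}{gr}
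\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\hocolim}{hocolim}
\numberwithin{equation}{section}

\title{Chromatic bounds in Floer homotopy via generating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dimension of a Liouville manifold bounds the chromatic complexity of its Floer homotopy types. Let $M$ be any stably framed Liouville manifold of dimension $2n$. Let $X$ be its spectral symplectic cohomology, the Floer spectrum of a Hamiltonian, or the Floer spectrum of two closed exact Lagrangian branes. After inverting the primes up to $6n+2$, the spectrum $X$ is a wedge of Moore spectra. At every prime $p$, its Morava $K$-theory of height $h$ is its mod $p$ homology with $v_h^{\pm1}$ adjoined as soon as $p^h>6n+2$. A bound linear in $n$ is necessary.

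The proof exhibits every finite Floer spectrum of this kind as a retract of a sublevel quotient of a generating function, whose variables form a chain of copies of $\bR^{4n}$. We then split such quotients by working along the chain one link at a time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Cohen--Jones--Segal \cite{cjs} proposed to assemble Floer moduli spaces of all dimensions into a spectrum. For a Liouville manifold $M$ with stably trivial tangent bundle, this was carried out by Large \cite{large}. He obtains spectra $HF(H,\bS)$, $SH(M,\bS)$ and $HF(L_0,L_1,\bS)$ whose homology groups are Hamiltonian Floer homology, symplectic cohomology and Lagrangian Floer homology. C\^ot\'e--Kartal \cite{ck1} equip $SH(M,\bS)$ with a circle action, which they combine with Morava $K$-theory in \cite{ck2}. Porcelli--Smith \cite{ps} study the obstructions to lifting Lagrangian Floer classes to the sphere spectrum, and Blakey \cite{blakey} studies the obstructions to splitting the Floer spectra of divisor complements.

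A basic question about these spectra is how much they know beyond their homology. If the indices of the generators lie in an interval of length $d$, then only the stable stems below $d$ can intervene. However, this gives no bound on a fixed manifold. Iterating a Hamiltonian diffeomorphism or a Dehn twist can spread the indices over arbitrarily long intervals, and $SH(M,\bS)$ need not be bounded in either direction. One might therefore expect every prime and every chromatic height to appear eventually. We show that they do not.

\subsection{A splitting theorem for Floer spectra}
By a \emph{Floer spectrum of $M$} we mean one of the following:
\begin{itemize}
\item $HF(H,\bS)$, for a non-degenerate Hamiltonian $H$ that is linear at infinity;
\item $SH(M,\bS)$;
\item $HF(L_0,L_1,\bS)$, for two transverse closed connected exact Lagrangian branes.
\end{itemize}
A brane is a Lagrangian with a null-homotopy of its stable Gauss map. We write $k(h)$ and $K(h)$ for connective and periodic Morava $K$-theory of height $h\geq1$ at a prime $p$.

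\begingroup
\def\thethm{\ref*{thm:main}}
\begin{thm}
Let $X$ be a Floer spectrum of a stably framed Liouville manifold of dimension $2n$.
\begin{enumerate}
\item After inverting $(6n+2)!$, the spectrum $X$ is the wedge of the Moore spectra of its integral homology groups.
\item If $p^h>6n+2$, then $k(h)\wedge X$ is a free $k(h)$-module. In particular,
\[K(h)_*(X)\cong H_*(X;\bF_p)[v_h^{\pm1}].\]
\end{enumerate}
\end{thm}
\addtocounter{thm}{-1}
\endgroup

Thus, away from an explicit finite set of primes, Floer homology determines the Floer homotopy type. At the remaining primes, only the heights $h\leq\log_p(6n+2)$ can give new ranks. Nothing is assumed about $M$ beyond the stable framing. It need not be Weinstein, and the two Lagrangians need not be related to each other in any way. For Hamiltonians, the splittings are compatible with the action filtration.

We do not claim that the constant $6n+2$ is optimal, but it cannot be replaced by anything below $n/4$; see Example~\ref{exmp:sharp}. As in \cite{ck1,ps}, we take the smooth structures and framings of Floer moduli spaces from \cite{large,fooo}. Section~\ref{subsec:reminders} states exactly what is used.

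\subsection{Floer spectra and chain functions}
A \emph{chain function of rank $N$} is a continuous function on some $(\bR^N)^m$ of the form
\begin{equation}\label{eq:chain}
S(q_0,\dots,q_{m-1})=\sum_{j\in\bZ/m}S_j(q_j,q_{j+1}).
\end{equation}
Given $a_0<a$, put
\[X_S(a_0,a):=\cone\big(\Sigma^\infty\{S<a_0\}_+\to\Sigma^\infty\{S<a\}_+\big).\]
Our main geometric result reduces Floer theory on an arbitrary $M$ to such functions.

\begingroup
\def\thethm{\ref*{thm:retract}}
\begin{thm}
Let $X_1\to\dots\to X_\ell$ be a sequence of action sublevels of $HF(H,\bS)$ or of $HF(L_0,L_1,\bS)$ on a stably framed Liouville manifold of dimension $2n$. Up to a common shift, it is a retract of a sequence of finite spectra $X_S(a_0,a_1)\to\dots\to X_S(a_0,a_\ell)$, where $S$ is a chain function of rank $4n$.
\end{thm}
\addtocounter{thm}{-1}
\endgroup

The length $m$ of the chain depends on all the data, but the rank does not. To prove this, we embed a large piece of $M\times\bC^{3n}$ in $\bC^{4n}$ and extend the Floer problem over the ambient space. The original flow category becomes a direct summand of the new one. We compare the latter with a generating function, using the relative modules of \cite{ck1}.

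The homotopy theoretic result, Theorem~\ref{thm:chain}, says that $X_S(a_0,a)$ splits in a range depending only on $N$. We call a filtration of a spectrum \emph{$w$-banded} if its $i$-th graded piece has homology in degrees $[i,i+w]$. Homology of high degree then sits low in the filtration, so no attaching map can span many more than $w$ degrees. Adding a link to the chain increases $w$ by $N$. The key point is that $w$ can be brought back to $0$ after each link, by lifting a Postnikov filtration from homology. This is done over a parameter space of dimension $2N+2$, so the errors never accumulate.

Several ideas here have earlier sources. Neeman \cite{neeman} showed that Moore spectra define a triangulated functor once $2$ is inverted, and Section~\ref{sec:banded} can be viewed as a version of this for diagrams. The use of a gap in homotopy groups to compare topology with algebra is familiar from chromatic algebraicity theorems such as \cite{pstragowski}. For loop spaces, simplifications at large primes go back to McGibbon--Wilkerson \cite{mw} and Anick \cite{anick}. Chain functions come from the broken trajectories of Chaperon \cite{chaperon}, and Kragh \cite{kragh} used such approximations to define Floer spectra in cotangent bundles. Our half-cylinders are adapted from Abbondandolo--Schwarz \cite{abs}, whose spectral use was proposed by Cohen \cite{cohen}. Embedding with large codimension is inspired by Shende \cite{shende}.

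\subsection{Other applications}
Since $SH(M,\bS)$ may be unbounded below, its vanishing does not follow formally from that of its homology. We show that only finitely many Morava $K$-theories can see the difference (Corollary~\ref{cor:vanishing}). We also show that every Floer class lifts to the sphere spectrum after inverting $(6n+2)!$, and that Morava $K$-theory barcodes agree with mod $p$ barcodes above our bound. At every prime, the dual Steenrod algebra coacts on Floer homology through a finitely generated subalgebra depending only on $n$ (Corollary~\ref{cor:steenrod}).

The splitting cannot be made compatible with loop rotation (Remark~\ref{rk:equivariant}). At large primes, the extra information in $SH(M,\bS)$ therefore lies in additional structure, such as the circle action of \cite{ck1}.

\section{Banded diagrams and Moore modules}\label{sec:banded}

This section contains the stable homotopy theory that we need. Ring spectra are associative ($E_1$), and modules are left modules.

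\subsection{Ring spectra with a gap}
\begin{defn}
Let $r\geq2$. A connective ring spectrum $R$ has \emph{gap $r$} if $\Lambda:=\pi_0R$ is $\bF_p$ or a localization of $\bZ$, the groups $\pi_iR$ are finite for $i>0$, and $\pi_iR=0$ for $0<i<r$.
\end{defn}

\begin{exmp}\label{exmp:gap}
If $p$ is the smallest prime exceeding $b\geq2$, then $\bS[1/b!]$ has gap $2p-3$. The ring spectrum $k(h)$ has gap $2p^h-2$; see \cite{angeltveit} for associativity. So does the Thom spectrum $y(h)$ of \cite{mrs}. Its mod $p$ homology is the following sub-Hopf algebra of the dual Steenrod algebra:
\[
B(h)=\bF_p[\xi_1,\dots,\xi_h]\otimes E(\tau_0,\dots,\tau_{h-1})\quad(p\text{ odd}),\qquad B(h)=\bF_2[\xi_1,\dots,\xi_h]\quad(p=2).
\]
\end{exmp}

Fix $R$ with gap $r$, and let $I$ be the fiber of $R\to\Lambda$. It is $r$-connective. For an $R$-module $X$, put $\ol X:=\Lambda\otimes_RX$ and $H_*(X):=\pi_*\ol X$. By the Hurewicz theorem, a bounded below module with no homology below degree $a$ is $a$-connective. For a $\Lambda$-module $A$, the \emph{Moore module} $M_R(A)$ is the cone of a map of free $R$-modules lifting a two-term free resolution of $A$. It is free if $\Lambda$ is a field.

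A \emph{diagram} on a finite poset $\cP$ is a functor from $\cP$ to the $\infty$-category of perfect modules. For $x\in\cP$, let $A\langle x\rangle$ be the functor with value $A$ at all $y\geq x$ and $0$ elsewhere. The diagrams $\Sigma^jR\langle x\rangle$ and $\Sigma^j\Lambda\langle x\rangle$ are called \emph{cells} of dimension $j$. A \emph{cell complex} is built from $0$ by attaching finitely many cells, in any order.

\begin{defn}
We say that $\cP$ has \emph{dimension at most $d$} if $\cP=\prod\cP_i$ and $d=\sum d_i$, where for each $i$ either all chains in $\cP_i$ have at most $d_i+1$ elements, or $\cP_i$ is linearly ordered and $d_i=1$.
\end{defn}

\begin{lem}\label{lem:cells}
If $\cP$ has dimension at most $d$, then any functor from $\cP$ to finitely generated discrete $\Lambda$-modules is equivalent to a cell complex with cells of dimensions in $[0,d+1]$.
\end{lem}
\begin{proof}
A functor $F$ from $\cP_i$ to an abelian category has a natural resolution of length at most $d_i$ by finite sums of functors $F(x)\langle x'\rangle$. In the first case this is the normalized bar resolution. In the second it is $\bigoplus F(j)\langle j+1\rangle\to\bigoplus F(j)\langle j\rangle$. Applying this to one factor at a time gives a resolution of length at most $d$ by finite sums of functors $A\langle x\rangle$. Each $A$ has a finite free resolution of length at most one.
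\end{proof}

\begin{lem}\label{lem:lift}
Let $X$ be an $a$-connective diagram of $R$-modules, and let $C$ be a cell complex over $\Lambda$ with cells of dimensions in $[a,a+r]$. Then every map $C\to\ol X$ is the reduction of a map $\tilde C\to X$, where $\tilde C$ is a cell complex over $R$ with corresponding cells.
\end{lem}
\begin{proof}
Suppose that we have lifted a subcomplex to $\tilde C'\to X$, and let $Z$ be the cone of this map. It is $a$-connective. Attaching a $j$-cell at $x$ and extending the map over it amounts to choosing an element of $\pi_j\ol{Z(x)}$. This element lifts to $\pi_jZ(x)$, because $I\otimes_RZ(x)$ is $(a+r)$-connective and $j\leq a+r$.
\end{proof}

\subsection{Narrowing the bands}
\begin{defn}
A \emph{$w$-banding} of a diagram $X$ is a finite decreasing filtration $\dots\to X^{i+1}\to X^i\to\dots$ of $X$ by diagrams such that, for all $i$ and $x$, the homology of $\gr^iX(x)=X^i(x)/X^{i+1}(x)$ lies in degrees $[i,i+w]$. We call $X$ \emph{$w$-banded} if it admits one.
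\end{defn}

\begin{note}\label{note:operations}
Pulling back along a map of posets preserves $w$-bandings. Suppose that all chains in $\cC$ have at most $N+1$ elements. Then the homotopy colimit over $\cC$ takes a $w$-banded diagram on $\cC\times\cP$ to a $(w+N)$-banded diagram on $\cP$, by the spectral sequence of a homotopy colimit. Similarly, taking cones sends a $w$-banded diagram on $\{0<1\}\times\cP$ to a $(w+1)$-banded diagram on $\cP$.
\end{note}

The next statement allows these operations to be iterated indefinitely.

\begin{prop}\label{prop:narrow}
If $\cP$ has dimension at most $d$ and $w+d+1\leq r$, then every $w$-banded diagram on $\cP$ is $0$-banded.
\end{prop}
\begin{proof}
Fix $a$. We prove the following by induction on $t$: if $X$ is $a$-connective and has a $w$-banding whose graded pieces have no homology above degree $t$, then $X$ has a $0$-banding with $\gr^iX=0$ for $i>t$. If $t<a$, then $X=0$.

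Suppose $t\geq a$, and let $Y=X^{t-w}$. Its homology lies in $[t-w,t]$. By Lemma~\ref{lem:cells}, the source of the truncation map $\Sigma^tH_t(Y)\to\ol Y$ is a cell complex with cells of dimensions in $[t,t+d+1]$. Since $t+d+1\leq t-w+r$, Lemma~\ref{lem:lift} lifts this map to some $T\to Y$. The homology of $T$ lies in degree $t$, and that of $Y/T$ lies in $[t-w,t-1]$.

Filter $X/T$ by $X^i/T$ for $i\leq t-w$ and by $0$ for $i>t-w$. The graded pieces are $Y/T$ and the $\gr^iX$ with $i<t-w$. This is a $w$-banding with no homology above degree $t-1$, and $X/T$ is $a$-connective. By induction, $X/T$ has a $0$-banding in indices at most $t-1$. Pull it back to $X$ and place $T$ in index $t$.
\end{proof}

\subsection{Algebraic sequences}
Let $\cB_R$ be the homotopy category of perfect $R$-modules equipped with a $0$-banding, with filtered maps as morphisms. Over $\Lambda$, a $0$-banding is the Postnikov filtration. Hence the analogous category $\cB_\Lambda$ is the perfect derived category of $\Lambda$.

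\begin{lem}\label{lem:moore}
The reduction functor $\cB_R\to\cB_\Lambda$ is an equivalence.
\end{lem}
\begin{proof}
For $X,Y\in\cB_R$, the fiber of reduction on filtered mapping spectra is built from finitely many spectra $\map_R(\gr^iX,I\otimes_R\gr^jY)$ with $j\geq i$. By Lemma~\ref{lem:lift}, $\gr^iX$ has cells only in dimensions $i$ and $i+1$. These spectra are therefore $(r-1)$-connective, so reduction is fully faithful. Every complex of $\Lambda$-modules is equivalent to the sum of its shifted homology groups, and these lift to Moore modules.
\end{proof}

Invert this equivalence and forget the filtration. We obtain a functor $\Phi$ from the perfect derived category of $\Lambda$ to the homotopy category of perfect $R$-modules. It satisfies $\ol{\Phi(C)}\cong C$ naturally, and $\Phi(C)\simeq\bigvee_i\Sigma^iM_R(H_iC)$.

\begin{defn}
A finite or infinite sequence $X_1\to X_2\to\cdots$ of perfect $R$-modules is \emph{algebraic} if there are maps $\theta_i:\Phi(\ol{X_i})\to X_i$ that reduce to the identity and form a map of sequences in the homotopy category.
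\end{defn}

The maps $\theta_i$ are equivalences by the Hurewicz theorem. Retracts of sequences will also be understood in the homotopy category.

\begin{lem}\label{lem:algebraic}
\leavevmode
\begin{enumerate}
\item A $0$-banded diagram on a finite linear order is an algebraic sequence.
\item A retract of an algebraic sequence is algebraic.
\item An infinite sequence is algebraic if all its finite initial segments are.
\item If $X$ is the homotopy colimit of an algebraic sequence, then $X\simeq\bigvee_j\Sigma^jM_R(H_jX)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from Lemma~\ref{lem:moore}. For (2), if $s:Y_\bullet\to X_\bullet$ has retraction $\rho$, use the maps $\rho_i\circ\theta_i\circ\Phi(\ol{s_i})$.

For (3), two choices of $\theta_i$ differ by an element coming from $\pi_0\map_R(\Phi(\ol{X_i}),I\otimes_RX_i)$. This group is finite, since the modules are perfect and the homotopy groups of $I$ are finite. So each initial segment admits a finite non-empty set of choices, and K\"onig's lemma applies.

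For (4), represent the sequence by $0$-banded modules and filtered maps, and take the colimit as a filtered module. This gives $X=\hocolim_{j\to-\infty}X^j$. Each $X^j$ is $j$-connective, and $H_l(X^j)\to H_l(X)$ is an isomorphism for $l\geq j$. In particular $\pi_jX^j=H_jX$, so there is a map $\Sigma^jM_R(H_jX)\to X^j$ inducing the identity on $H_j$. The resulting maps $\bigvee_{l\geq j}\Sigma^lM_R(H_lX)\to X^j$ are homology isomorphisms of bounded below modules, hence equivalences. Now let $j\to-\infty$.
\end{proof}

\section{The sublevel sets of a chain function}\label{sec:chain}

We now apply Proposition~\ref{prop:narrow} once for each link of a chain.

\begin{thm}\label{thm:chain}
Let $S$ be a chain function of rank $N\geq1$. Let $a_0<a_1<\dots<a_\ell$ be such that the spectra $X_i=X_S(a_0,a_i)$ are finite. If $R$ has gap $r\geq3N+3$, then the sequence $R\wedge X_1\to\dots\to R\wedge X_\ell$ is algebraic.
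\end{thm}

We first replace the sublevel sets by cubical complexes. For an integer $\nu\geq1$, let $Q_\nu$ be the box $[-\nu,\nu]^N$ divided into cubes of side $2^{-\nu}$. For closed cubes $\sigma,\sigma'$ of $Q_\nu$, of any dimension, let $s_j^\nu(\sigma,\sigma')$ be the maximum of $S_j$ on $\sigma\times\sigma'$. Let $Z(\nu,t)\subset Q_\nu^m$ be the union of the cells $\sigma_0\times\dots\times\sigma_{m-1}$ with $\sum_js_j^\nu(\sigma_j,\sigma_{j+1})\leq t$. Put
\[
Y(\nu,i):=\cone\big(\Sigma^\infty Z(\nu,a_0-1/\nu)_+\to\Sigma^\infty Z(\nu,a_i-1/\nu)_+\big).
\]

\begin{lem}\label{lem:discrete}
There are $\nu_1<\dots<\nu_\ell$ such that $X_\bullet$ is a retract of $Y(\nu_1,1)\to\dots\to Y(\nu_\ell,\ell)$.
\end{lem}
\begin{proof}
The complexes $Z(\nu,a-1/\nu)$ increase with $\nu$ and lie in $\{S<a\}$. Every compact subset of $\{S<a\}$ lies in one of them. Hence $X_i=\hocolim_\nu Y(\nu,i)$. As $X_i$ is finite, $Y(\nu,i)\to X_i$ has a section for large $\nu$.

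Suppose that $\nu_i$ and a section have been chosen, and choose a section for $X_{i+1}$. The two resulting maps $X_i\to Y(\nu,i+1)$ become homotopic in $X_{i+1}$. Since $X_i$ is finite, they are already homotopic at some $\nu=\nu_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Let $\cC$ be the poset of closed cubes of $Q_{\nu_\ell}$, ordered by \emph{reverse} inclusion. Its chains have at most $N+1$ elements. For $\sigma,\sigma'\in\cC$ and $1\leq i\leq\ell$, let $s_j(\sigma,\sigma',i)$ be the value of $s_j^{\nu_i}$ on the smallest cubes of $Q_{\nu_i}$ containing $\sigma$ and $\sigma'$. If there are no such cubes, let it be $+\infty$. This function is non-increasing in all three variables.

For $1\leq j\leq m$, define a subposet of $\cC^{j-1}$ by
\[
U_j(\sigma_0,\sigma_j,t,i):=\Big\{(\sigma_1,\dots,\sigma_{j-1})\ :\ \sum_{l=0}^{j-1}s_l(\sigma_l,\sigma_{l+1},i)\leq t\Big\},
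\]
and put $F_j:=R\wedge\Sigma^\infty|U_j|_+$. These subposets increase with each of the four variables. They depend on $t\in[-\infty,\infty)$ only through its position relative to a finite set of real numbers. Thus $F_j$ is pulled back, by rounding $t$ down, from a diagram on
\[
\cC\times\cC\times\{\text{a finite linear order}\}\times\{1,\dots,\ell\}.
\]
This poset has dimension at most $2N+2$, whatever the value of $j$.

We claim that every $F_j$ is $0$-banded. The values of $F_1$ are $R$ and $0$, so this holds for $j=1$. The poset $U_{j+1}(\sigma_0,\sigma_{j+1},t,i)$ is the Grothendieck construction of the functor
\[
\sigma_j\mapsto U_j\big(\sigma_0,\sigma_j,t-s_j(\sigma_j,\sigma_{j+1},i),i\big).
\]
By Thomason's theorem \cite{thomason}, the nerve of a Grothendieck construction is naturally equivalent to the homotopy colimit of the nerves. Therefore
\begin{equation}\label{eq:recursion}
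F_{j+1}(\sigma_0,\sigma_{j+1},t,i)\simeq\hocolim_{\sigma_j\in\cC}F_j\big(\sigma_0,\sigma_j,t-s_j(\sigma_j,\sigma_{j+1},i),i\big).
\end{equation}
If $F_j$ is $0$-banded, then $F_{j+1}$ is $N$-banded by Note~\ref{note:operations}. Since $N+(2N+2)+1\leq r$, it is $0$-banded by Proposition~\ref{prop:narrow}. This proves the claim.

In the same way, the poset of cells of $Z(\nu_i,t)$, subdivided as a subcomplex of $Q_{\nu_\ell}^m$, is the Grothendieck construction of $\sigma\mapsto U_m(\sigma,\sigma,t,i)$. Hence the diagram $(t,i)\mapsto R\wedge\Sigma^\infty Z(\nu_i,t)_+$ is $N$-banded. Consequently $i\mapsto R\wedge Y(\nu_i,i)$ is an $(N+1)$-banded diagram on a linear order. It is $0$-banded by Proposition~\ref{prop:narrow}. We conclude by Lemma~\ref{lem:algebraic}(1),(2) and Lemma~\ref{lem:discrete}.
\end{proof}

\section{Floer spectra in Euclidean space}\label{sec:euclid}

The goal of this section is to identify the Floer spectra of $\bC^N$, together with their action filtrations, with the sublevel quotients of chain functions of rank $N$.

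\subsection{Reminders on Floer spectra}\label{subsec:reminders}
A \emph{Floer problem} consists of an exact symplectic manifold $(W,d\lambda)$ with a stable trivialization of $TW$, a Hamiltonian $H_t$, and compatible almost complex structures $J_t$. In the \emph{closed} case, $t$ ranges over $\mathbb I=S^1$. In the \emph{open} case, $\mathbb I=[0,1]$ and we are also given two exact Lagrangian branes.

The \emph{generators} are the orbits or chords of $X_H$, where $d\lambda(X_H,\cdot)=-dH$. The action is $\cA(x)=\int x^*\lambda-H\,dt$, corrected in the open case by primitives of $\lambda$ on the Lagrangians. Trajectories solve
\begin{equation}\label{eq:floer}
\partial_su+J(\partial_tu-X_H)=0.
\end{equation}
As in \cite{ck1}, the input is at $s=+\infty$, and the action decreases from input to output.

A window $(a,b)$ is \emph{regular} if $a$ and $b$ are not actions of generators, it contains finitely many generators, these are non-degenerate, and the trajectories between them are regular and remain in a compact set. We use the following foundational results.

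\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The broken trajectories in a regular window form a framed flow category $\cM$. Regular moduli spaces of half-cylinders, or of once-punctured discs, with exact Lagrangian boundary conditions likewise compactify to manifolds with corners, whose faces are given by the breaking of trajectories. Here the Floer data may depend on the domain and on a finite dimensional parameter. See \cite[\S6]{large} and \cite{fooo}, and also \cite[\S\S6.2, 7]{ck1} and \cite{ps}.

\item\label{F2} The framings are obtained by gluing caps to the linearized operators. Up to homotopy, they depend only on the stable trivialization and the brane structures, and stabilization changes them by a shift. The moduli spaces of half-cylinders and discs are framed compatibly, relative to the index bundle of their boundary condition. See \cite[\S\S7--8]{large} and \cite[\S\S5.1, 6.3]{ck1}.

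\item\label{F3} A finite framed flow category has a geometric realization, which is a finite spectrum with one cell for each object. Subcategories closed under outgoing morphisms give cofiber sequences. A framed $P$-relative module consists of compact moduli spaces $\cN(x)$ as in \ref{F1}, with compatible maps $\ev:\cN(x)\to P$. By Pontryagin--Thom collapse, it induces a map from the realization to a Thom spectrum over $P$, compatibly with such subcategories. See \cite[\S\S2, 3.2]{ck1}.
\end{enumerate}
We write $HF^{(a,b)}$ for the realization associated with the window $(a,b)$.

Now identify $\bC^N$ with $T^*\bR^N$, with coordinates $z=(q,y)$ and $\lambda=y\,dq$. Let $V=\{q=0\}$.

\begin{defn}
A Floer problem on $\bC^N$ with its standard trivialization is \emph{Euclidean} if, outside a compact set, $J$ is standard and $H_t=\frac12\vartheta(t)|z|^2+c(t)$. In the closed case we require $\int\vartheta\notin2\pi\bZ$. In the open case we require $\int\vartheta\notin\pi\bZ$, and that both Lagrangians equal $V$.
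\end{defn}

\begin{note}\label{note:gauge}
Let $g_t$ be a path of Hamiltonian diffeomorphisms of $\bC^N$ that are scalar rotations outside a compact set. In the closed case, assume that it is a loop. The substitution $u\mapsto g_t(u)$ identifies a Floer problem with another one, whose Hamiltonian is $G_t+H_t\circ g_t^{-1}$, where $G$ generates $g$. It changes the action by a constant. If the Lagrangians are contractible, it changes the framings only by a shift, since all the data in \ref{F2} then live over contractible spaces. We call this a \emph{gauge transformation}.
\end{note}

\begin{prop}\label{prop:euclid}
Consider a Euclidean problem on $\bC^N$, and $a_0<\dots<a_\ell$ such that the windows $(a_0,a_i)$ are regular. Then there are a chain function $S$ of rank $N$, a constant $c$ and an integer $e$, together with equivalences
\[
HF^{(a_0,a_i)}\simeq\Sigma^eX_S(a_0+c,a_i+c)
\]
that are compatible as $i$ varies.
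\end{prop}

The constant $c$ comes from two gauge transformations, and we absorb it into the $a_i$ below.

\subsection{Broken trajectories}\label{subsec:broken}
We begin with a trick from convex Hamiltonian mechanics, cf.\ \cite{ekeland}. The second derivatives of $H$ in $z$ are bounded. After a gauge transformation by the loop generated by $-\pi\kappa|z|^2$, for a large integer $\kappa$, we may therefore assume that $H_t$ is uniformly concave. Put
\[
L(t,q,v):=\min_y\big(y\cdot v-H_t(q,y)\big).
\]
This function is smooth and uniformly concave in $v$, and it has bounded second derivatives in $(q,v)$.

Choose $m$ large. By the Poincar\'e inequality, $\int L$ is uniformly concave on the space of $H^1$ paths on $[j/m,(j+1)/m]$ with given endpoints $q_j,q_{j+1}$. So it has a unique critical point there. This is a non-degenerate maximum, it depends smoothly on the endpoints, and it is the projection of a trajectory of $X_H$. Call the maximal value $S_j(q_j,q_{j+1})$.

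Let $P$ be the space of $\mathbf q=(q_0,\dots,q_m)$ with $q_0=q_m$ in the closed case, and with $q_0=q_m=0$ in the open case. Put $S=\sum S_j$. This is a chain function of rank $N$. In the open case, the term that closes the chain is $S_{m-1}(q_{m-1},0)+S_0(0,q_1)$.

Let $c_{\mathbf q}:[0,1]\to\bR^N$ be the broken extremal through $\mathbf q$. The partial derivatives of $S$ are the jumps of its momentum. Hence the critical points $\mathbf q_x$ of $S$ correspond to the generators $x$. We have $S(\mathbf q_x)=\cA(x)$, and $\mathbf q_x$ is non-degenerate exactly when $x$ is.

The field $X_H$ differs by a bounded amount from its linear part at infinity. Thus $c_{\mathbf q}$ and $\nabla S(\mathbf q)$ differ by bounded amounts from their counterparts for the linear flow. Those are linear and injective in $\mathbf q$, the second because of our condition on $\int\vartheta$. Consequently,
\begin{equation}\label{eq:proper}
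|\mathbf q|\leq C\big(1+|\nabla S(\mathbf q)|\big),\qquad|\mathbf q|\leq C\big(1+\|c_{\mathbf q}\|_{L^2}\big).
\end{equation}
In particular, $S$ satisfies the Palais--Smale condition, and Morse theory applies to it in any regular window.

To remove the corners of $c_{\mathbf q}$, choose a smooth homeomorphism $\tau$ of $[0,1]$ that fixes the points $j/m$, is flat at these points, and has $\tau'>0$ elsewhere. Then $\gamma_{\mathbf q}:=c_{\mathbf q}\circ\tau$ is smooth in $(\mathbf q,t)$. The Hamiltonian $\hat H_t:=\tau'(t)H_{\tau(t)}$ is obtained from $H$ by the gauge transformation $\phi_H^{\tau(t)}(\phi_H^t)^{-1}$, and we use it from now on. By the definition of $L$,
\begin{equation}\label{eq:legendre}
\cA(z)\geq S(\mathbf q)\quad\text{for every path }z(t)=(\gamma_{\mathbf q}(t),y(t)).
\end{equation}

\subsection{A $P$-relative module}
Choose $\epsilon>0$ such that $[a_0-\epsilon,a_0]$ contains no critical value of $S$. Choose a family $J_{s,t}$ on $[0,\infty)\times\mathbb I$ that equals $J_t$ for $s\geq1$ and is standard outside a compact subset of $\bC^N$. For a generator $x$ in $(a_0,a_\ell)$, consider the pairs $(\mathbf q,u)$ such that
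\begin{itemize}
\item $\mathbf q\in P$ and $S(\mathbf q)>a_0-\epsilon$;
\item $u:[0,\infty)\times\mathbb I\to\bC^N$ solves \eqref{eq:floer} for $(\hat H,J_{s,t})$ and converges to $x$, and in the open case $u(s,0),u(s,1)\in V$;
\item $u(0,t)$ lies in the cotangent fiber over $\gamma_{\mathbf q}(t)$.
\end{itemize}
Let $\cN(x)$ be the space of such pairs, together with their breakings at $s=+\infty$, and set $\ev(\mathbf q,u)=\mathbf q$.

\begin{note}
The boundary condition is a translate of $V$, so it can be made constant at the cost of an inhomogeneous term depending on $\mathbf q$. In the open case, take $J_{s,t}$ independent of $(s,t)$ near the two corners of the half-strip. As $\hat H$ and $\gamma_{\mathbf q}$ vanish to infinite order at $t=0,1$, conformally straightening the corners gives a smooth problem on a once-punctured disc. So these are moduli spaces of the kind covered by \ref{F1}.
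\end{note}

By \eqref{eq:legendre}, the energy of $u$ satisfies
\begin{equation}\label{eq:energy}
E(u)=\cA(x)-\cA(u(0,\cdot))\leq\cA(x)-S(\mathbf q).
\end{equation}
Thus $S\circ\ev\leq\cA(x)$ on $\cN(x)$, with equality only at the \emph{stationary solution} $(\mathbf q_x,x)$. Moreover, breaking occurs only at generators in the window. By Lemma~\ref{lem:estimate} below and Floer compactness, the subset $\{S\circ\ev\geq a\}$ of $\cN(x)$ is compact for each $a>a_0-\epsilon$.

The next lemma is our version of the automatic transversality statement in \cite{abs}.

\begin{lem}\label{lem:stationary}
For any $J_{s,t}$, the stationary solution is regular. At this solution, $d\ev$ maps the tangent space of $\cN(x)$ isomorphically onto a complement of the positive eigenspace $E^+$ of $d^2S(\mathbf q_x)$.
\end{lem}
\begin{proof}
The Hessian of $\cA$ at $x$ is the form
\[
\fh(\xi,\eta)=\int\big(\xi_y\cdot\dot\eta_q+\eta_y\cdot\dot\xi_q-\hat H''(\xi,\eta)\big)\,dt
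\]
on $H^1$ paths satisfying the boundary conditions. For $v\in T_{\mathbf q_x}P$, let $\gamma'_v$ be the derivative of $\gamma_{\mathbf q}$ in the direction $v$. Let $\mathcal L$ be the space of paths $\xi$ with $\xi_q=\gamma'_v$ for some $v\in E^+$. We first make two observations.
\begin{enumerate}[label=(\roman*)]
\item $\fh\geq0$ on $\mathcal L$. Indeed, differentiating \eqref{eq:legendre} twice gives $\fh(\xi,\xi)\geq d^2S(v,v)$.

\item $\fh\leq0$ on the $\fh$-orthogonal complement of $\mathcal L$. Let $\zeta$ lie in this complement. Orthogonality to all $\xi$ with $\xi_q=0$ says that $\dot\zeta_q=\hat H_{yq}\zeta_q+\hat H_{yy}\zeta_y$. Hence $\zeta_q$ is a $C^1$ function of $\tau$. Moreover $\fh(\zeta,\xi)=\fb(\zeta_q,\xi_q)$ for $\xi=\zeta$ and for $\xi\in\mathcal L$, where $\fb$ is the Hessian of $\int L\,d\tau$.

The $H^1$ variations split $\fb$-orthogonally into two subspaces. The first consists of the $\gamma'_v$, on which $\fb=d^2S$. The second consists of the variations vanishing at the points $j/m$, on which $\fb$ is negative definite. As $\zeta_q$ is orthogonal to $\gamma'_v$ for all $v\in E^+$, we get $\fb(\zeta_q,\zeta_q)\leq0$.
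\end{enumerate}

Let $\langle\cdot,\cdot\rangle_s$ be the $L^2$ product defined by $J_{s,t}$ along $x$. Define $A_s$ by $\langle A_s\xi,\eta\rangle_s=\fh(\xi,\eta)$. This operator is invertible, since $x$ is non-degenerate. The linearization of \eqref{eq:floer} is $D\xi=\partial_s\xi-A_s\xi$. It suffices to prove that the Fredholm operator $D$ is bijective when restricted to the sections with $\xi(0)\in\mathcal L$.

If $D\xi=0$, then $\frac{d}{ds}\fh(\xi,\xi)=2\|A_s\xi\|_s^2$. Hence
\[
\fh(\xi(0),\xi(0))=-2\int_0^\infty\|A_s\xi\|_s^2\,ds,
\]
and (i) forces $\xi=0$.

Next let $\eta$ be orthogonal to the image of $D$. It is smooth and decays exponentially. Write $\eta=A_s\zeta$, so that $\int\fh(D\xi,\zeta)\,ds=0$ for all admissible $\xi$. Integration by parts shows that $\partial_s\zeta=-A_s\zeta$ and that $\zeta(0)$ is $\fh$-orthogonal to $\mathcal L$. Hence
\[
\fh(\zeta(0),\zeta(0))=2\int_0^\infty\|\eta\|_s^2\,ds,
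\]
and (ii) forces $\eta=0$.
\end{proof}

For any other solution, $\partial_su$ is non-zero on a dense set, by unique continuation. By Lemma~\ref{lem:estimate}, every solution meets a fixed ball at some $s\in[1/3,2/3]$. So a generic perturbation of $J_{s,t}$ with compact support makes all solutions regular. By \ref{F1} and \ref{F2}, the spaces $\cN(x)$ then form a framed $P$-relative module, except that they need not be compact. The virtual bundle on $P$ is trivial, because $P$ is contractible.

\begin{proof}[Proof of Proposition~\ref{prop:euclid}]
Apply the collapse construction of \ref{F3} and pass to the quotient by $\{S\leq a_0\}$. The embeddings and tubular neighborhoods are only needed near the compact sets $\{S\circ\ev\geq a_0-\epsilon/2\}$, because everything outside these sets is sent to the base point. So the non-compactness of $\cN(x)$ is harmless. By \eqref{eq:energy}, we obtain compatible maps
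\[
f_a:HF^{(a_0,a)}\to\Sigma^e\Sigma^\infty\big(\{S<a\}/\{S\leq a_0\}\big)\simeq\Sigma^eX_S(a_0,a)
\]
for all regular values $a\leq a_\ell$ above $a_0$.

To see that these are equivalences, we argue by induction over the critical values, as in \cite[\S3.3]{ck1}. Let $a<a'$ enclose exactly one critical value $b$. The map induced on the cones is a map between two wedges of spheres, both indexed by the generators of action $b$. Its $(x,x')$ entry on homology is the intersection number of $\ev:\cN(x)\to P$ with the stable manifold of $\mathbf q_{x'}$ for $-\nabla S$.

On this stable manifold $S\geq b$. By \eqref{eq:energy}, the intersection is therefore empty if $x'\neq x$, and is the stationary solution if $x'=x$. In the latter case, Lemma~\ref{lem:stationary} shows that it is transverse and that the dimensions are complementary. So the matrix is diagonal with entries $\pm1$, and the map of cones is an equivalence.
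\end{proof}

\section{Floer spectra of Liouville manifolds}\label{sec:liouville}

In this section we transplant a Floer problem from a Liouville manifold to Euclidean space, and deduce the main theorem. Let $M$ be a stably framed Liouville manifold of dimension $2n$. Put $N=4n$ and $W=M\times\bC^{3n}$, and let $\phi^T$ be the Liouville flow of $W$, which is radial on the second factor. Fix a Liouville domain $M_0\subset M$ with completion $M$. In the open case, we take it to contain both Lagrangians in its interior. We write $B(\delta)\subset\bC^{3n}$ for the ball of radius $\delta$.

\subsection{Embedding in Euclidean space}
\begin{lem}\label{lem:embed}
For some $\delta>0$, there is an exact symplectic embedding $\iota:M_0\times B(\delta)\to\bC^N$ such that the standard trivialization pulls back, up to stable homotopy, to the given one.
\end{lem}
\begin{proof}
Choose a smooth embedding $b:M_0\to\bR^N$, and extend the Liouville form to a section $\beta$ of $b^*T^*\bR^N$. The embeddings $f_t=(b,t\beta):M_0\to T^*\bR^N$ satisfy $f_t^*(y\,dq)=t\lambda$. So $f_1$ is exact symplectic. Its symplectic normal bundle has complex rank $3n$, and the stable framing of $M$ determines a stable trivialization of it. Since $U/U(3n)$ is $6n$-connected, this comes from an actual trivialization. Now apply the symplectic neighborhood theorem.
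\end{proof}

We fix such a homotopy and use it to identify the two trivializations. For any compact $D\subset W$ and all large $T$, the map
\[
\iota_T:=e^{T/2}\,\iota\circ\phi^{-T}
\]
is an exact symplectic embedding of a neighborhood of $D$, again compatible with the trivializations. The next lemma shows that any brane becomes a piece of a Hamiltonian image of $\bR^N$.

\begin{lem}\label{lem:brane}
Let $L\subset\operatorname{int}M_0$ be a closed connected exact Lagrangian brane, let $E\subset\bC^{3n}$ be a Lagrangian subspace, and let $D\subset W$ be compact. For all large $T$, there is a compactly supported Hamiltonian isotopy taking $\bR^N$ to a Lagrangian $\tilde L$ with
\[
\tilde L\cap\iota_T(D)=\iota_T\big((L\times E)\cap D\big).
\]
The brane structure carried along from $\bR^N$ agrees there, up to a shift, with that of $L\times E$.
\end{lem}
\begin{proof}
We first move the germ $\Gamma$ of $\iota(L\times E)$ along $\iota(L\times0)$ into $\bR^N$. The maps $f_t|_L$ are exact isotropic embeddings, so they are induced by an ambient Hamiltonian isotopy. We may thus assume that $\Gamma$ is a germ along $b(L)\subset\bR^N$.

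The brane structure is a stable homotopy from $T\Gamma|_{b(L)}$ to the constant plane $\bR^N$. The Lagrangian planes containing a given tangent space of $b(L)$ form a copy of $U(3n)/O(3n)$, whose inclusion in $U/O$ is $3n$-connected. As $3n\geq n+1$, we may assume that the homotopy runs through such planes. It is then a path of Lagrangian subbundles of the symplectic normal bundle of $b(L)$. This path is induced by a path of automorphisms of that bundle, generated by fiberwise quadratic forms. Extend these forms to Hamiltonians vanishing to second order along $b(L)$. Their flow realizes the homotopy and makes $\Gamma$ tangent to $\bR^N$ along $b(L)$.

Now $\Gamma$ is the graph of $dg$, for a function $g$ vanishing to third order along $b(L)$. Scaling $g$ to zero moves $\Gamma$ into $\bR^N$ without changing its tangent planes along $b(L)$. Reversing all these isotopies, we obtain a Hamiltonian image $L'$ of $\bR^N$ that contains a neighborhood of $\iota(L\times0)$ in $\iota(L\times E)$, with the right brane structure.

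Since $N+2n<2N$, a generic Hamiltonian perturbation away from a smaller such neighborhood ensures that $L'$ meets $\iota(M_0\times0)$ only in $\iota(L\times0)$. By compactness, there is then a $\delta'>0$ with
\[
L'\cap\iota\big(M_0\times B(\delta')\big)=\iota\big(L\times(E\cap B(\delta'))\big).
\]

Finally, let $L^T$ be the image of $L$ under the time $-T$ Liouville flow of $M$. As $L$ is exact, the isotopy from $L$ to $L^T$ is generated by a Hamiltonian $G_t$ supported in $\operatorname{int}M_0$. Let $\chi$ be a radial cut-off function supported in $B(\delta')$ and equal to $1$ on $B(\delta'/2)$. The flow of $\chi G_t$ preserves the norm on $\bC^{3n}$. So it takes $L'$ to a Lagrangian that meets $\iota(M_0\times B(\delta'/2))$ exactly in the image of $L^T\times(E\cap B(\delta'/2))$. For large $T$ we have $\phi^{-T}(D)\subset M_0\times B(\delta'/2)$, and we finish by dilating by $e^{T/2}$.
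\end{proof}

\subsection{The retraction}
\begin{thm}\label{thm:retract}
Let $X_1\to\dots\to X_\ell$ be a sequence of action sublevels of $HF(H,\bS)$ or of $HF(L_0,L_1,\bS)$ on a stably framed Liouville manifold of dimension $2n$. Up to a common shift, it is a retract of a sequence of finite spectra $X_S(a_0,a_1)\to\dots\to X_S(a_0,a_\ell)$, where $S$ is a chain function of rank $4n$.
\end{thm}
\begin{proof}
Write $X_i=HF^{(a_0,a_i)}$, where $a_0$ lies below all actions. Consider the following \emph{product problem} on $W$, with the split almost complex structure. In the closed case, the Hamiltonian is $H+\frac12|z|^2$. In the open case, the Hamiltonian is zero, and the Lagrangians are $L_0\times\bR^{3n}$ and $L_1\times i\bR^{3n}$. The second factor has a single non-degenerate generator, so the second component of any trajectory is constant. Hence the product problem has the same flow category as the original one, with the framing shifted.

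Let $D\subset W$ be the compact set given by Lemma~\ref{lem:confine} for the energy $a_\ell-a_0+1$. Choose $T$ large. We extend the product problem from $\iota_T(D)$ to $\bC^N$.

In the closed case, extend the Hamiltonian and the almost complex structure so that they equal $\frac12|z|^2$ and the standard structure outside a compact set. This is a Euclidean problem.

In the open case, extend the almost complex structure in the same way, and use the Lagrangians $\tilde L_0,\tilde L_1$ of Lemma~\ref{lem:brane}. Modify $\tilde L_1$ by a radial Hamiltonian flow that is the identity on a large ball and multiplication by $i$ near infinity. There is now a path $g_t$ as in Note~\ref{note:gauge} with $g_0(\tilde L_0)=V=g_1(\tilde L_1)$. It transforms our problem into a Euclidean one.

Call a generator \emph{inner} if it lies in $\iota_T(D)$. The inner generators are those of the product problem, and their actions are unchanged up to a common constant, which we absorb into the $a_i$. Every other generator meets the complement of $\iota_T(D)$. By perturbing the Hamiltonian, or the Lagrangians, in this complement, we make all generators non-degenerate. By then perturbing $J$ there, we make all trajectories with a non-inner asymptote regular \cite{fhs}. We move the $a_i$ slightly, if necessary, to avoid the new actions.

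By Lemma~\ref{lem:confine}, any trajectory in the window $(a_0,a_\ell)$ with one inner asymptote stays in $\iota_T(D)$. It is therefore a trajectory of the product problem, and its other asymptote is also inner. So the window is regular, and its flow category is the disjoint union of the original flow category and another one. By Lemmas~\ref{lem:embed} and~\ref{lem:brane} and by \ref{F2}, the framing on the first part is the original one up to a shift. Hence $X_\bullet$ is a shifted wedge summand of the sequence of Euclidean Floer spectra. Now apply Proposition~\ref{prop:euclid}.
\end{proof}

\subsection{The splitting theorem}
We first prove a statement for general coefficients.

\begin{thm}\label{thm:general}
Let $M$ be a stably framed Liouville manifold of dimension $2n$, and let $R$ have gap $r\geq12n+3$. Then every finite sequence of action sublevels of $R\wedge HF(H,\bS)$ or of $R\wedge HF(L_0,L_1,\bS)$ is algebraic. Moreover, for every Floer spectrum $X$ of $M$,
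\[
R\wedge X\simeq\bigvee_j\Sigma^jM_R\big(H_j(X;\pi_0R)\big).
\]
\end{thm}
\begin{proof}
The first claim follows from Theorem~\ref{thm:retract}, Theorem~\ref{thm:chain} and Lemma~\ref{lem:algebraic}(2). It implies the second claim, except for $X=SH(M,\bS)$.

In that case, we use a standard cofinal sequence $H_1\leq H_2\leq\cdots$. Each $H_i$ is small on $M_0$. Outside $M_0$, it is a small perturbation of a convex function $\psi_i$ of the Liouville coordinate $\rho$. Choose the sequence, together with Liouville domains $M_i$, so that $M_i$ contains all orbits of $H_i$ and $H_i$ is linear near and outside $\partial M_i$. Require also that $(H_j,J_j)=(H_i,J_i)$ on $M_i$ for $j\geq i$, with $J_i$ cylindrical near $\partial M_i$.

An orbit at level $\rho$ has action close to $\rho\psi_j'(\rho)-\psi_j(\rho)$, which increases with $\rho$. So the orbits of $H_j$ outside $M_i$ have larger action than those inside. By the maximum principle of \cite[Lemma 7.2]{as}, trajectories and monotone continuation solutions between orbits in $M_i$ remain in $M_i$. A constant homotopy induces the identity \cite[\S5.4]{ck1}. It follows that
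\[
HF(H_1,\bS)\to\dots\to HF(H_\ell,\bS),
\]
with its continuation maps, is a sequence of action sublevels of $HF(H_\ell,\bS)$. After smashing with $R$, it is algebraic for every $\ell$. We conclude by Lemma~\ref{lem:algebraic}(3),(4).
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a Floer spectrum of a stably framed Liouville manifold of dimension $2n$.
\begin{enumerate}
\item After inverting $(6n+2)!$, the spectrum $X$ is the wedge of the Moore spectra of its integral homology groups.
\item If $p^h>6n+2$, then $k(h)\wedge X$ is a free $k(h)$-module. In particular,
\[K(h)_*(X)\cong H_*(X;\bF_p)[v_h^{\pm1}].\]
\end{enumerate}
\end{thm}
\begin{proof}
By Example~\ref{exmp:gap}, both $\bS[1/(6n+2)!]$ and $k(h)$ have gap at least $12n+3$. Apply Theorem~\ref{thm:general}.
\end{proof}

\subsection{Applications}
We keep the notation of Theorem~\ref{thm:main}.

\begin{cor}\label{cor:vanishing}
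If the integral symplectic cohomology of $M$ vanishes, then $SH(M,\bS)[1/(6n+2)!]=0$. Moreover, $K(h)\wedge SH(M,\bS)=0$ for all primes $p$ and heights $h\geq1$, with the possible exception of the finitely many pairs satisfying $p^h\leq6n+2$. \qed
\end{cor}

\begin{cor}
The Hurewicz map $\pi_*X\to H_*(X;\bZ)$ is split surjective after inverting $(6n+2)!$. If $p^h>6n+2$, then the $K(h)$-homology of the action filtration of $HF(H,\bS)$ or $HF(L_0,L_1,\bS)$ is isomorphic, as a persistence module, to its mod $p$ homology with $v_h^{\pm1}$ adjoined.
\end{cor}
\begin{proof}
The first claim holds for any wedge of Moore spectra. For the second, the filtration has finitely many steps and is algebraic over $R=k(h)$. When $\Lambda$ is a field, $\pi_*\Phi(C)=\pi_*R\otimes_\Lambda H_*(C)$ naturally in $C$.
\end{proof}

\begin{cor}\label{cor:steenrod}
If $p>6n+2$, then all reduced powers $\mathrm P^i$, $i>0$, vanish on $H^*(X;\bF_p)$. For any $p$, if $p^h>6n+2$, then the coaction of the dual Steenrod algebra on $H_*(X;\bF_p)$ takes values in $B(h)\otimes H_*(X;\bF_p)$. In particular, the Milnor operations $Q_t$ with $t\geq h$, and $\mathrm P^s_t$ with $t>h$, all vanish.
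\end{cor}
\begin{proof}
The first claim follows from Theorem~\ref{thm:main}(1). For the second, $y(h)\wedge X$ is a free $y(h)$-module by Theorem~\ref{thm:general}. Hence $B(h)\otimes H_*(X;\bF_p)$ is generated over $B(h)$ by primitive elements. Let $\Gamma$ be the quotient of the dual Steenrod algebra by the ideal generated by the positive degree part of $B(h)$. It coacts trivially on $B(h)$, hence on the tensor product, and hence on $H_*(X;\bF_p)$. The subalgebra of $\Gamma$-coinvariants in the dual Steenrod algebra is $B(h)$, which proves the claim.
\end{proof}

\begin{exmp}\label{exmp:sharp}
Fix $p$ and $h$. The operation $Q_h$ is non-zero on the first cohomology of the $2p^h$-skeleton of $B\bZ/p$. Embed a simplicial model of this skeleton in $\bR^{4p^h+1}$, and let $Q$ be the boundary of a smooth regular neighborhood $U$. Then $Q$ is a stably parallelized closed manifold of dimension $n=4p^h$. The inclusion $Q\to U$ is $2p^h$-connected, so $Q_h$ is non-zero on $H^1(Q;\bF_p)$.

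Give $T^*Q$ the induced stable framing. By the spectral Viterbo isomorphism \cite[\S6.4]{ck1}, $SH(T^*Q,\bS)$ is a shift of $\Sigma^\infty\mathcal LQ_+$, which has $\Sigma^\infty Q_+$ as a retract. Its smash product with $k(h)$ is therefore not free. For $h=1$, it is also not $p$-locally a wedge of Moore spectra. So both parts of Theorem~\ref{thm:main} require a bound of at least $n/4$.
\end{exmp}

\begin{rk}\label{rk:equivariant}
There is no such bound for the homotopy quotient by the circle action of \cite{ck1}. Already for $M=T^*S^1$, the loops of degree $p$ contribute a shifted copy of $\Sigma^\infty B\bZ/p_+$, on which every $Q_h$ is non-zero. Exactness is also needed for Theorem~\ref{thm:main}(1). The Floer homotopy type of a projective space is built from stunted projective spaces \cite{cjs}, and these carry non-zero reduced powers at every prime.
\end{rk}

\section{Compactness}\label{sec:compact}

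It remains to prove the two a priori estimates used above.

\begin{lem}\label{lem:estimate}
In the setting of Section~\ref{sec:euclid}, fix $E>0$. The pairs $(\mathbf q,u)$ of energy at most $E$ have uniformly bounded $\mathbf q$ and uniformly bounded image. The same holds for the images of trajectories of any Euclidean problem. Moreover, $\min_{s\in[1/3,2/3]}\|u(s,\cdot)\|_\infty$ has a bound that depends on $J$ only through $\sup|J|$.
\end{lem}
\begin{proof}
Write the Hamiltonian vector field as $X_\infty$ plus a bounded term, where $X_\infty$ is linear. By our condition on $\int\vartheta$, the operator $z\mapsto\dot z-X_\infty z$ is an isomorphism from $H^1$ paths satisfying the boundary conditions to $L^2$. Hence \eqref{eq:floer} gives
\[
\|u(s,\cdot)\|_{H^1}\leq C\big(1+\|\partial_su(s,\cdot)\|_{L^2}\big).
\]
This proves the last claim. It also bounds $u$ in $H^1([s,s+1]\times\mathbb I)$, uniformly in $s$. Taking the trace at $s=0$ bounds $\gamma_{\mathbf q}$ in $L^2$. The linear counterpart of $\gamma_{\mathbf q}$ is still injective in $\mathbf q$, so $\mathbf q$ is bounded, as in \eqref{eq:proper}.

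Put $w=u-(\gamma_{\mathbf q},0)$, or $w=u$ for a trajectory. Then $w$ has boundary values in $V$, and we extend it across the boundary by reflection. For a large constant $C_0$, the almost complex structure is standard wherever $|w|\geq C_0$, and there $|\bar\partial w|\leq C|w|$. Choose a bounded measurable complex matrix function $B$ with $\bar\partial w=Bw$ on this set.

On any disc of a sufficiently small fixed radius, we can solve $\bar\partial\Psi=B\Psi$ with $\|\Psi-1\|_\infty\leq1/2$, by a contraction argument. Then $\Psi^{-1}w$ is holomorphic wherever its norm exceeds $2C_0$. So $\max(|\Psi^{-1}w|,3C_0)$ is subharmonic. The mean value inequality now turns the $L^2$ bound into a pointwise bound.
\end{proof}

The second estimate follows the method of Groman \cite{groman}. The point is that it does not depend on the ambient problem.

\begin{lem}\label{lem:confine}
Consider the product problem on $W$ from the proof of Theorem~\ref{thm:retract}, and fix $E>0$. There is a compact set $D\subset W$, containing all generators in its interior, with the following property. Suppose that $D$ is embedded in another Floer problem whose Hamiltonian, almost complex structure and Lagrangians restrict on $D$ to those of $W$. Then every trajectory of that problem with energy at most $E$ and with one asymptote in $D$ is contained in $D$.
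\end{lem}
\begin{proof}
Give $W$ the product of the conical metric on $M$ and the flat metric. It has bounded geometry, and so do the two Lagrangians in the open case. The Hamiltonian flow $\varphi^t$ of the product problem is uniformly bi-Lipschitz for bounded $t$, because on each factor it commutes with the Liouville flow near infinity.

\emph{Step 1.} The paths $z$ in $W$ that satisfy the boundary conditions and have $\|\dot z-X(z)\|_{L^2}^2\leq2E$ lie in a compact set $D_0$, where $X$ is the Hamiltonian vector field. Indeed, the path $(\varphi^t)^{-1}z(t)$ has bounded length. In the closed case, $\varphi^1$ therefore moves $z(0)$ a bounded distance. But its displacement function is proper, since the slope of $H$ is not a Reeb period and the rotation of $\bC^{3n}$ fixes only the origin. In the open case, the distance to $L_1\times i\bR^{3n}$ is a proper function on $L_0\times\bR^{3n}$. We enlarge $D_0$ so that it contains all generators in its interior.

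\emph{Step 2.} If $D$ is a sufficiently large neighborhood of $D_0$, then any solution $u$ of energy at most $E$ with $u(s_0,\cdot)\subset D_0$ maps $[s_0-1,s_0+1]\times\mathbb I$ into $D$. To see this, work on the rectangle $[s_0-2,s_0+2]\times[0,1]$ in the open case. In the closed case, work on $[s_0-2,s_0+2]\times[-1,2]$ in the universal cover.

Where $u$ lies in $D$, the graph of $(\varphi^t)^{-1}u$ is pseudoholomorphic for a uniformly tame structure of bounded geometry, and its area is at most $3E+12$. By the monotonicity inequality \cite{sikorav}, each small ball of fixed radius that is centered on the graph over $[s_0-1,s_0+1]\times[0,1]$, well inside $D$, contains a definite amount of this area. If $u$ left $D$ over the smaller rectangle, we could follow a path from $\{s=s_0\}$ to its first exit. Along it we would find a number of disjoint such balls proportional to the distance from $D_0$ to $\partial D$. This is impossible once that distance is large.

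\emph{Step 3.} Let $u$ be a trajectory as in the statement. Near the given asymptote we have $u(s_0,\cdot)\subset D_0$. By Step 2, $u$ lies in $D$ over $[s_0-1,s_0+1]$. Each of the intervals $[s_0+\frac12,s_0+1]$ and $[s_0-1,s_0-\frac12]$ contains an $s$ with $\|\partial_su(s,\cdot)\|_{L^2}^2\leq2E$. For such $s$, Step 1 gives $u(s,\cdot)\subset D_0$. Repeating the argument in both directions covers the whole domain.
\end{proof}

\end{document}
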